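# The filling radius of complex projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine Gromov's filling radius of $\mathbb{CP}^n$ for all but finitely many $n$. For the Fubini–Study metric of diameter $\pi/2$, it equals
$$\frac12\arccos\frac1{2\cos\frac{\pi}{4q+2}},$$
where $q$ is the largest prime power dividing $n$.

## 1. Introduction

The filling radius of a closed oriented Riemannian manifold $X$ is the infimum of the $\rho$ for which the integral fundamental class vanishes in the $\rho$-neighbourhood of $X\subset L^\infty(X)$ [G]. Give $\mathbb{CP}^n$ the metric $\cos d(x,y)=|\langle x,y\rangle|$. For $M\ge3$ put
$$D_M=\arccos\frac1{2\cos(\pi/2M)}.$$
Then $D_3=\frac12\arccos(-\frac13)$, and $D_M$ increases to $\pi/3$.

**Previous results.** Katz [K1] computed the filling radii of spheres and real projective spaces. He also proved $\operatorname{FillRad}X\le\frac13\operatorname{diam}X$ and
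$$0.477\ldots=\tfrac12D_3\le \operatorname{FillRad}\mathbb{CP}^n\le\tfrac\pi6=0.523\ldots$$
In [K3] he showed that the lower bound is attained for $n=2$, that it is not attained for $n=3$, and that it is attained for all $n$ if rational coefficients are used. See also [CK, KL, LMO]. To my knowledge, the filling radius was not known for any $n\ge3$, nor was its behaviour as $n\to\infty$.

**Theorem A.** *Let $q(n)$ be the largest prime power dividing $n\ge2$. Then*
$$\operatorname{FillRad}\mathbb{CP}^n\le\tfrac12D_{2q(n)+1},$$
*and equality holds for all but finitely many $n$.*

In particular
$$\operatorname{FillRad}\mathbb{CP}^n=\frac\pi6-\frac{\pi^2}{16\sqrt3\,(2q(n)+1)^2}+O(q(n)^{-4}).$$
So the filling radius tends to one third of the diameter, and it is not eventually monotone in $n$. The proof of equality uses compactness and does not identify the finite exceptional set. By Katz's theorem that set contains $n=2$.

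**Method.** We start from the idea of Mémoli and Wang [MW] that neighbourhoods of $X$ can be studied through labelled configurations, one number of labels at a time. Let $Y_r(X)$ be the fat realization of the simplicial space
$$[k]\mapsto\{x\in X^{k+1}:\operatorname{diam}x<r\}.$$
By [MW, Propositions 2.6 and 2.9] and [LMO], $Y_r(X)$ is weakly equivalent to the Vietoris–Rips complex at scale $r$. It is also weakly equivalent, compatibly with the inclusion of $X$, to the $r/2$-neighbourhood of $X$. Thus the filling radius is half the scale at which $[X]$ dies in $Y_r(X)$.

The critical configurations are the pyramids over odd polygons [K2], which are the one-layer Lovász stacks of [MW]. Sections 2–4 prove that they are extremal, uniformly in the dimension. Section 5 shows that killing $[\mathbb{CP}^n]$ requires many labels. Section 6 constructs the filling.

## 2. Configurations of diameter less than $\pi/3$

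We represent points of $\mathbb P(\ell^2)$ by unit vectors. Inner products are linear in the second variable. A *configuration* is a finite set of diameter less than $\pi/3$, so all $|\langle x,y\rangle|>\frac12$. Consider the Bargmann phase
$$\omega(x,y,z)=\arg\big(\langle x,y\rangle\langle y,z\rangle\langle z,x\rangle\big).$$

If the three moduli $g_i$ are at least $\frac12$, the Gram determinant $1-\sum g_i^2+2g_1g_2g_3\cos\omega\ge0$ shows that $\omega=\pi$ only when all $g_i=\frac12$ and $x+y+z=0$ for suitable phases. Call such a triple a *great triangle*. It is determined by any two of its vertices.

On a configuration we therefore have $\omega\in(-\pi,\pi)$. Define
$$2\pi\chi(a,b,c,d)=\omega(b,c,d)-\omega(a,c,d)+\omega(a,b,d)-\omega(a,b,c).\tag{2.1}$$
This is a locally constant alternating cocycle with values in $\{0,\pm1\}$. It is essentially the obstruction cocycle behind the lower bounds in [G, K1]. It defines an alternating trilinear form on formal differences of points by $\hat\chi(b-a,c-a,d-a)=\chi(a,b,c,d)$.

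- The *type* of a tuple is the function $\chi$ on its labels.
- A quadruple is *essential* if $\chi\ne0$ on it.
- Points $x,x'$ are *twins* if $\chi(x,x',\cdot,\cdot)=0$. Exchanging twins preserves $\chi$.
- A configuration is *reduced* if no two distinct points are twins. On $S^2$ these are the separable sets of [K2].

A projective line is a round 2-sphere, on which $\omega$ is proportional to signed area. There a quadruple is essential exactly when its convex hull contains the centre.

Take orthonormal $p,e$, a number $s\in[\frac12,\frac1{\sqrt3}]$, and finitely many unit complex numbers $\zeta$, no two opposite. For the apex $p$ and the points $sp+\sqrt{1-s^2}\,\zeta e$, the essential quadruples consist of $p$ and three $\zeta$'s surrounding $0$. Such a nonzero type is reduced exactly when the $\zeta$'s alternate with their negatives around the circle. It is then the type of the *pyramid* $\Pi_M$, where $M$ is odd, $\zeta$ runs over the $M$-th roots of unity, and $s=\cos D_M$. Direct calculation gives $\operatorname{diam}\Pi_M=D_M$.

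**Theorem B.** *There is $N_0$ such that every reduced configuration with $N\ge N_0$ points and diameter at most $D_{N+1}$ has the type of $\Pi_{N-1}$ and has diameter at least $D_{N-1}$. In particular, $N$ is even.*

The proof begins with four lemmas. In the first three, all points lie in one configuration and may repeat.

**Lemma 1.** *Given $p,y_1,\dots,y_4$, with indices mod 4, put $\alpha_k=\omega(p,y_k,y_{k+1})$, $g_k=|\langle y_k,y_{k+1}\rangle|$ and $\lambda_k=\frac{2g_k-1}{2g_k+1}>0$. Then*
$$\Big|\sum_k\big(\alpha_k+2\arctan(\lambda_k\tan\tfrac{\alpha_k}2)\big)\Big|\le2\pi.$$

*Proof.* For vectors $W_k$ and angles $\psi_k>0$ with sum $\pi$, we have the Oppenheim-type inequality
$$2\Big|\sum\operatorname{Im}\langle W_k,W_{k+1}\rangle\Big|\le\sum\cot\psi_k\,|W_{k+1}-W_k|^2.\tag{2.2}$$
To prove it, join $W_k$ to $W_{k+1}$ in time $2\psi_k$ by a path $A+Be^{it}$. This path contributes $\frac12\cot\psi_k|W_{k+1}-W_k|^2-\operatorname{Im}\langle W_k,W_{k+1}\rangle$ to $\int_0^{2\pi}(|W'|^2-\operatorname{Im}\langle W,W'\rangle)$. The integral is nonnegative by Fourier expansion. Reversing the order gives the other sign.

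Choose phases with $a_k=\langle p,y_k\rangle>\frac12$. Put $G_k=\langle y_k,y_{k+1}\rangle=g_ke^{i\alpha_k}$ and $t_k=\sqrt{(a_k+a_{k+1})^2-1}$. The function $\sqrt{b(b+2)}$ is increasing and subadditive, so $t_k\le t_{k-1}+t_{k+1}$. Hence there are $r_k\in\mathbb R^2\subset\mathbb C^2$ with $|r_{k+1}-r_k|=t_k$. For $W_k=(-1)^k(y_k-a_kp)\oplus r_k$ we get
$$|W_{k+1}-W_k|^2=1+2\operatorname{Re}G_k>0,\qquad \operatorname{Im}\langle W_k,W_{k+1}\rangle=-\operatorname{Im}G_k.$$

The $k$-th summand in the lemma is $2A_k$, where $A_k=\arg(1+2G_k)$. If $\sum A_k>\pi$, choose $\psi_k>\frac\pi2-A_k$ with sum $\pi$. The right side of (2.2) is then less than $2\sum\operatorname{Im}G_k$, a contradiction. The lower bound is symmetric. ∎

**Lemma 2.**

(a) *For an essential quadruple, all four terms in (2.1) have the sign of $\chi$.*

(b) *For each $\varepsilon>0$ there is $c>0$ such that every face of an essential quadruple with sides at least $\varepsilon$ has $|\omega|\ge c$.*

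(c) *We always have $|\hat\chi(a'-a,b'-b,c'-c)|\le1$.*

*Proof.* (a) Otherwise the three faces at some vertex $p$ have phases with $\alpha_1+\alpha_2+\alpha_3\ge2\pi$. All three are then positive. This contradicts Lemma 1 with a repeated $y_k$.

(b) Take a limit of essential quadruples $(p,y_1,y_2,y_3)$ with $\omega(y_1,y_2,y_3)\to0$, in which the $y_k$ remain distinct. The limits $\alpha_k\in[0,\pi]$ have sum $2\pi$. If one vanishes, the other two faces are great triangles with a common side, and two $y_k$ coincide. So all $\alpha_k>0$, and Lemma 1 forces $\lambda_k\to0$.

We may therefore assume $\langle y_i,y_j\rangle=\frac12$ for $i\ne j$. The numbers $z_k=\langle y_k,p\rangle$ have distinct arguments, and their convex hull contains $0$. Hence $|\sum z_k|<|z_i|+|z_j|$ for some $i\neq j$. Projecting $p$ onto the span of the $y_k$ gives the contradiction
$$1\ge2\sum|z_k|^2-\tfrac12\Big|\sum z_k\Big|^2>2\sum|z_k|^2-|z_i|^2-|z_j|^2\ge1.$$

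(c) Let $(y_1,\dots,y_4)=(b,c,b',c')$. The quantity to be bounded is $\sum\chi_k$, where $\chi_k=\chi(a,a',y_k,y_{k+1})$. Write $\alpha_k,\alpha_k'$ for the phases of Lemma 1 with apex $a,a'$, and put $\nu_k=\omega(a,a',y_k)$. Then
$$2\pi\chi_k=\alpha'_k-\alpha_k+\nu_{k+1}-\nu_k.$$
By (a), $\chi_k=1$ implies $\nu_k<0<\nu_{k+1}$. So if $\sum\chi_k\ge2$, then $(\chi_k)=(1,0,1,0)$ up to rotation. It follows that $\alpha_k'>\alpha_k$ for every $k$, and that $\sum(\alpha_k'-\alpha_k)=4\pi$. The sums in Lemma 1 for $a'$ and $a$ then differ by more than $4\pi$, which is impossible. ∎

**Lemma 3.** *There are no essential quadruples $Q=(a_1,a_1',a_2,a_3)$ and $Q'=(b_1,b_1',b_2,b_3)$ with*
$$\chi(a_1,a_1',b,c)=\chi(b_1,b_1',a,c)=0\qquad(a\in Q,\ b\in Q',\ c\in Q\cup Q').$$

*Proof.* For $\sigma\in S_3$ put $d_\sigma=\hat\chi(a_1-b_{\sigma1},a_2-b_{\sigma2},a_3-b_{\sigma3})$. Replacing $a_1$ by $a_1'$ adds $\chi(Q)$. Independently, replacing $b_1$ by $b_1'$ adds $-\operatorname{sgn}(\sigma)\chi(Q')$. All four resulting values lie in $\{0,\pm1\}$, so
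$$2d_\sigma=-\chi(Q)+\operatorname{sgn}(\sigma)\chi(Q').$$
Thus $\sum d_\sigma=-3\chi(Q)$ is odd. Now expand $\sum d_\sigma$ trilinearly about a base point. Terms with at least two $b$'s cancel, and every other term occurs two or six times. So the sum is even, a contradiction. ∎

**Lemma 4.** *For each $\varepsilon>0$, the $\varepsilon$-separated subsets of reduced configurations have bounded size.*

*Proof.* Otherwise take an ultraproduct. We get a set of labelled unit vectors in a Hilbert space, with all $|\langle x,y\rangle|\ge\frac12$, containing an infinite separated sequence. It carries a cocycle $\chi$ without twins, for which Lemmas 2(b) and 3 hold.

Call a sequence $(x_i)$ *spread* if it is uniformly separated, converges weakly to a vector $x$, and satisfies $\langle x_i,x_j\rangle\to|x|^2$ as $i\ne j$ tend to infinity. A sequence with no Cauchy subsequence has a spread subsequence. For a spread sequence $(x_i)$:

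1. For each $b$, we have $\chi(x_i,x_j,b,\cdot)=0$ for all large $i,j$.
2. If $(b_k)$ is spread, then for all large $i,j$ we have $\chi(x_i,x_j,b_k,\cdot)=0$ for $k\ge k(i,j)$.

Indeed, in both cases the triple product tends to a positive number while the sides stay bounded below, so Lemma 2(b) applies.

Fix a spread sequence and large $i\ne i'$. Choose $y,z$ with $\chi(x_i,x_{i'},y,z)\ne0$. By statement 2 and the cocycle identity, $\chi(x_i,x_j,y,z)$ or $\chi(x_{i'},x_j,y,z)$ is nonzero for every large $j$. After reindexing, we obtain essential quadruples $Q_i=(x_i,x_i',y_i,z_i)$ such that $x_1,x_1',x_2,x_2',\dots$ is spread.

Along a Cauchy subsequence of $(y_i)$ we would have $\omega(x_i,x_i',y_i)\to0$, contrary to Lemma 2(b). So we may assume that $(y_i)$, and likewise $(z_i)$, is spread. By statements 1 and 2, the quadruples $Q_i,Q_k$ contradict Lemma 3 when $k\gg i\gg1$. ∎

## 3. A length inequality

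Call a set $V=-V$ of unit vectors *admissible* if all inner products of its elements lie in
$$R=\{z=x+iy:\ |z|\le1,\ 3|z|^2\ge1+2|x|\}.$$
This is the unit disc minus the open discs of radius $\frac23$ about $\pm\frac13$. Its only real points are $\pm1$, and $x^2+3y^2\ge1$ on $R$.

We will use the following formulas. Suppose a Lipschitz curve $\gamma$ of unit vectors has constant speed $\kappa$ and satisfies $\gamma(\phi+\pi)=-\gamma(\phi)$. Put $\theta=\operatorname{Im}\langle\gamma,\gamma'\rangle$. Let $w_l$, for odd $l$, be the squared norms of its Fourier coefficients. Then
$$\sum w_l=1,\qquad \sum lw_l=\frac1\pi\int_0^\pi\theta,\qquad\sum l^2w_l=\kappa^2.\tag{3.1}$$

**Proposition 5.** *Every infinite admissible set lies on such a curve $\gamma$ which is simple, has admissible image, and satisfies $\theta\ge\sqrt{2/3}\,\kappa$. Moreover*
$$L:=\int_0^\pi\sqrt{3\theta^2-2\kappa^2}\,d\phi\le\pi,$$
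*with equality only if $\gamma(\phi)=e^{i\phi}e$ for a unit vector $e$.*

*Proof.* Enlarge the set to a maximal admissible set $\Gamma$. It is closed. It is also compact, because the inner products along a subsequence of a separated sequence would tend to a number in $[0,1)$. Write $u\to v$ if $\operatorname{Im}\langle u,v\rangle>0$.

*Step 1: order.* Suppose $v_0\to v_1,v_2,v_3$ and $v_1\to v_2\to v_3\to v_1$. Put $y_{ij}=\operatorname{Im}\langle v_i,v_j\rangle$. In the real exterior algebra we have $|y_{ij}|\ge|v_i\wedge v_j|/\sqrt3$. Hence
$$y_{01}y_{23}+y_{02}y_{31}+y_{03}y_{12}\ge|v_0\wedge v_1\wedge v_2\wedge v_3|.$$
Wirtinger's inequality for the Kähler form is the reverse inequality. Equality forces the $v_i$ to be a real orthonormal basis of a complex 2-plane. So any three of them determine the fourth up to sign.

Add a fifth vector $v\ne\pm v_i$ from $\Gamma$. In a tournament on five vertices, an even number of 4-subsets contain exactly one cyclic triple. So $v$ lies in such a subset. After a sign change, the preceding argument applies to that subset and gives $v=\pm v_i$, a contradiction.

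Thus for $v_0\in\Gamma$, the compact set $\Gamma_+=\{v\in\Gamma:\operatorname{Im}\langle v_0,v\rangle\ge0\}$ is linearly ordered by $\to$, from $v_0$ to $-v_0$.

*Step 2: no gaps.* Suppose $u_0\to u_1$ are consecutive. Write $u_0=b+f$ and $u_1=b+e^{it_1}f$ with $b\perp f$ and $0<t_1<\pi$. The condition $\langle u_0,u_1\rangle\in R$ gives $|b|^2\le\frac13$. So the arc $u(t)=b+e^{it}f$, $0\le t\le t_1$, has velocity $i\theta u+h$ with $h\perp u$ and $|h|\le\theta/\sqrt2$.

Let $v\in\Gamma$. Choose its sign so that both ends of $z(t)=\langle v,u(t)\rangle=x+iy$ have $y\ge0$. At both ends,
$$x'\le-\theta y+\theta\sqrt{(1-|z|^2)/2}\le0.$$
Now $z(t)$ turns counterclockwise, by less than $\pi$, on a circle $C$ contained in the closed unit disc. It therefore stays on the upper half of $C$, and $y\ge0$ throughout.

Suppose $z(t)$ entered the removed disc about $\frac13$. Then $C$ would cross the boundary of that disc at two points with $y\ge0$ and pass below it between them. So $C$ would enclose $1$ or cross that boundary at $1$. Both are impossible inside the unit disc. The other removed disc is symmetric, so $z(t)\in R$.

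Also $\langle u(t),u(t')\rangle=\langle u_0,u(t'-t)\rangle\in R$ for $t\le t'$. We can thus add $\pm u(t)$ to $\Gamma$, contrary to maximality.

So $\Gamma_+$ is an arc. For nearby $u\to v$, admissibility gives
$$\operatorname{Im}\langle u,v-u\rangle\ge(\sqrt{2/3}-o(1))|v-u|.$$
The arc is therefore rectifiable, and this gives $\gamma$.

*Step 3: if $\kappa\ge\frac74$, then $w_1>0.68$.* Follow $z=\langle\gamma(\phi),\gamma(\phi+\psi)\rangle$ for $0<\psi<\pi$, as a function of arclength $\kappa\psi$. Points of $R$ with $0\le y<1/\sqrt3$ have $|x|>\frac23$. If $x>\frac23$, then $1-x\le y^2$ and $1-|z|^2\le\frac23y^2$. In this region
$$y'\ge\sqrt{\tfrac23}\,(1-y^2)-\tfrac{\sqrt2}3y\ge\sqrt{\tfrac23}\,\big(1-\tfrac2{\sqrt3}y\big).$$
The solution of the corresponding equation starting at $0$ is concave and reaches $1/\sqrt3$ at time $\frac{3\ln3}{2\sqrt2}<\frac76$. The same argument applies backwards from $\psi=\pi$. Hence
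$$y\ge\tfrac1{\sqrt3}\min\{1,\tfrac32\psi,\tfrac32(\pi-\psi)\}.$$
The average of $y$ over $\phi$ is $\sum w_l\sin l\psi$. Integrating against $\frac2\pi\sin\psi$ gives
$$w_1-w_{-1}\ge\frac4{\pi\sqrt3}\cdot\frac{\sin(2/3)}{2/3}>0.68.$$

*Step 4: the inequality.* Put $\mu=\sum mw_{2m+1}$ and $E=\sum m^2w_{2m+1}\ge|\mu|$. If $\mu<0$, then $L\le\int_0^\pi\theta<\pi$. So assume $\mu\ge0$.

We claim that $\mu^2\le0.32E$. If $\kappa\ge\frac74$, this follows from Step 3 and Cauchy–Schwarz. Otherwise $1+8\mu\le\kappa^2<\frac{49}{16}$, so $\mu<0.32$ and the claim again holds. By concavity and (3.1),
$$(L/\pi)^2\le3(1+2\mu)^2-2(1+4\mu+4E)=1+4\mu+12\mu^2-8E\le1-0.16E.$$
Equality $L=\pi$ forces $E=0$, that is, $w_1=1$. ∎

## 4. Proof of Theorem B

Take a sequence of reduced configurations $S$ with $N=|S|\to\infty$ and $\operatorname{diam}S\le D_{N+1}$. It suffices to prove the conclusion along a subsequence. Define $s$ and $\eta$ by
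$$s=\cos\operatorname{diam}S=\frac1{2\cos(\eta/2)}.$$
Then $\eta\ge\pi/(N+1)$. The diameter bound to be proved is $(N-1)\eta\le\pi$.

### Step 1: the limit

By Lemma 4, after unitary motions all the sets $S$ lie in one compact set: move successively finer nets into fixed finite-dimensional subspaces. We may assume that the sets $S$, and their sets of essential quadruples, converge in the Hausdorff metric.

Let $\mathcal T$ consist of the triples $\{\xi,y,z\}$ for which $(\xi,\xi,y,z)$ is a limit of essential quadruples. By (2.1), these are great triangles. Outside any neighbourhood of their vertices, $S$ has boundedly many points. In particular $\mathcal T\ne\emptyset$ and $\eta\to0$.

*Any two triangles $T,T'\in\mathcal T$ meet.* Indeed, apply Lemma 3 to quadruples approximating them. In the limit it yields a great triangle inside $T\cup T'$ that meets both. This triangle has two vertices in one of $T,T'$, and so equals it.

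### Step 2: cones

Given distinct $y,z\in S$, choose phases with $\langle y,z\rangle=-g$, where $g\ge s$. There are orthonormal $a,f$ with
$$y,z=-\sqrt{\tfrac{1-g}2}\,a\pm\sqrt{\tfrac{1+g}2}\,f.$$
Write $w\in S$ as $\alpha a+\beta f+n$, with $\alpha\ge0$ and $n\perp a,f$. The inequalities $|\langle w,y\rangle|,|\langle w,z\rangle|\ge s\ge\frac12+\frac{\eta^2}{16}$ give
$$g|\beta|^2\ge\tfrac{1-g}2|n|^2+\sqrt{1-g^2}\,\alpha|\operatorname{Re}\beta|+\tfrac3{32}\eta^2.$$
As $g\to\frac12$ and $w\to a$, it follows that
$$\operatorname{Re}\beta=O(|\beta|^2),\qquad(3+o(1))(\operatorname{Im}\beta)^2\ge|\beta|^2+|n|^2+\tfrac38\eta^2.\tag{4.1}$$
The triple product of $w,y,z$ has imaginary part $-g\sqrt{1-g^2}\,\alpha\operatorname{Im}\beta$. So if $(x,x',y,z)$ is essential, then $\operatorname{Im}\beta$ has opposite signs at $x$ and $x'$, by Lemma 2(a).

Near a vertex $\xi$, identify each point with its projection to $\xi^\perp$, choosing its phase so that the $\xi$-component is positive. For a triangle $T=\{\xi,\frac12\xi\pm\frac{\sqrt3}2f\}$ put $h_T=\operatorname{Im}\langle f,\cdot\rangle$.

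Fix $\varepsilon>0$. There are a ball $B$ about $\xi$ and finitely many $T\in\mathcal T$ through $\xi$ with the following property for large $N$. For any distinct $x,x'\in S\cap B$, there are one of these $T$ and a point $c$ such that
$$h_T(x-c)\,h_T(x'-c)<0,\qquad(3+\varepsilon)h_T(w-c)^2\ge|w-c|^2+\tfrac38\eta^2\quad(w\in S\cap B).\tag{4.2}$$

To see this, choose an essential quadruple $(x,x',y,z)$. If $B$ is small, then $\{x,y,z\}$ is close to the compact set of triangles of $\mathcal T$ through $\xi$. Take $c=a$. The coordinates in (4.1) are $C^1$-close to the fixed ones, and $\varepsilon$ absorbs the errors.

By Minkowski's inequality, (4.2) implies
$$(3+\varepsilon)h_T(x-x')^2\ge|x-x'|^2+\tfrac32\eta^2.\tag{4.3}$$

### Step 3: a common apex

We claim that for every vertex $\xi$ and all small $\rho$,
$$\limsup\ \eta\,|S\cap B(\xi,\rho)|\le C_\xi\,\rho.\tag{4.4}$$
Take $\varepsilon=1$, and let $J$ be the number of triangles used in Step 2. For $x$ in the ball, let $x'$ be its nearest neighbour there. Classify $x$ by the triangle $T$ of this pair and by the number $\delta=2^j\eta/2$, $j\ge0$, with $\delta\le|x-x'|<2\delta$.

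If $x,w$ belong to one class and $|h_T(w-x)|\le\delta$, then (4.2) gives $|w-x|\le10\delta$. By (4.3), the $J$ functionals map a class to a $\delta/2$-separated subset of $\ell_\infty^J$. So a slab of $h_T$-width $\delta$ contains at most $21^J$ points of the class, and the class has $O(\rho/\delta)$ points. Summing over $T$ and $j$ proves (4.4).

Since $\liminf\eta N\ge\pi$, the family $\mathcal T$ is infinite. Its members must then have a common vertex $p$. Otherwise each point would lie in at most three triangles, and all triangles meet a fixed one.

For a unit vector $v\perp p$ put $v^\sharp=\frac12p+\frac{\sqrt3}2v$. The triangles of $\mathcal T$ are $\{p,v^\sharp,(-v)^\sharp\}$, with $v$ in an infinite compact set $V=-V$. The inequalities $|1\pm3\langle v,v'\rangle|\ge2$ say that $V$ is admissible. Let $\gamma$ be the curve from Proposition 5.

### Step 4: counting

Write points near $V^\sharp$ as $x=a_xp+b_xv_x$, with $a_x,b_x>0$ and $v_x\perp p$ a unit vector. The point $v^\sharp$ lies in only one triangle of $\mathcal T$, for which $f=\frac{\sqrt3}2p-\frac12v$. The differential of $x\mapsto v_x$ at $v^\sharp$ is
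$$\beta f+n\mapsto-\tfrac{4i}{\sqrt3}(\operatorname{Im}\beta)v+\tfrac2{\sqrt3}n.$$
So for each $\varepsilon>0$, (4.3) shows that distinct $x,x'\in S$ sufficiently close to $v^\sharp$ satisfy
$$(3+\varepsilon)\big(\operatorname{Im}\langle v,v_{x'}-v_x\rangle\big)^2\ge2|v_{x'}-v_x|^2+4\eta^2.\tag{4.5}$$
By compactness this is uniform in $v\in V$.

Cut $\gamma$ into short arcs. For an arc $I$ meeting $V$, choose $v\in I\cap V$ and put
$$\tau_I(u)=\big((3+\varepsilon)(\operatorname{Im}\langle v,u\rangle)^2-2|u|^2\big)^{1/2}.$$
This Lorentzian norm is superadditive on its forward cone, and that cone contains the forward chords of $I$.

Order the points of $S$ near $(I\cap V)^\sharp$ by $\operatorname{Im}\langle v,v_x\rangle$. By (4.5), consecutive differences of the $v_x$ have $\tau_I\ge2\eta$. Let $N\to\infty$ and then shrink the neighbourhood. In the limit, $2\eta$ times the number of these points is at most $\tau_I$ of the chord joining the ends of $I$.

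Sum over $I$, and let first the mesh and then $\varepsilon$ tend to zero. By (4.4), the points near $p$ contribute nothing. We obtain
$$\limsup\eta N\le\frac12\int_{[0,2\pi]\cap\gamma^{-1}(V)}\sqrt{3\theta^2-2\kappa^2}\,d\phi\le\pi.$$
Equality must hold. Hence $V=\{e^{i\phi}e\}$ is a full circle, and each arc of it of length $l$ accounts for $(l/2+o(1))/\eta$ points.

A limit point $ap+be+n$ of the sets $S$, with $a\ge\frac12$, satisfies $\big|a-\sqrt3|b|\big|\ge1$, because it is within $\pi/3$ of every point of $V^\sharp$. This forces it to lie in $\{p\}\cup V^\sharp$.

### Step 5: only one point is near $p$

Suppose the points of $S$ near $p$ form a set of diameter $\delta>0$ in our coordinates. Then $\delta\to0$, and $\delta\ge\eta/2$ by (4.3).

By Step 4 and (4.3), any small ball about $e^\sharp$ contains a pair $x,x'\in S$ at distance $O(\eta)$. Complete it to an essential quadruple $(x,x',p',y)$, labelled so that $p'\to p$. By (2.1), $|\omega(p',x,y)|\ge\pi-O(\eta)$.

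Apply (4.1) to the pair $x,y$. At $p'$ we have $\operatorname{Im}\beta=O(\eta)$, so $d(p',a)=O(\eta)$. Every point of $S$ near $p$ therefore has $\operatorname{Re}\beta=O(\delta^2)$. If $w,w'$ realize the diameter $\delta$, we get $\operatorname{Re}\langle f,w-w'\rangle=o(\delta)$. Here, along a subsequence, $f$ tends to a vector of $V$ close to $\pm e$.

Repeating this near $(ie)^\sharp$ gives $\langle e,w-w'\rangle=o(\delta)$. That contradicts (4.3) at $p$, where every $h_T$ has the form $\operatorname{Im}\langle e^{i\phi}e,\cdot\rangle$. So there is a single point near $p$. After unitary motions tending to the identity, we may assume it is $p$ itself.

### Step 6: the type and the sharp bound

Let $x,y\in S\setminus\{p\}$, and suppose $z=\langle v_x,-v_y\rangle$ is close to $1$. Then $|\langle x,y\rangle|=|b_xb_yz-a_xa_y|$ is decreasing in $a_x$ and $a_y$, and both are at least $s$. So $|(1-s^2)z-s^2|\ge s$, which is equivalent to
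$$(1+2\cos\eta)|z|^2\ge1+2\operatorname{Re}z.\tag{4.6}$$

By (4.5) and (4.6), the vectors $\pm v_x$ are distinct, and any two nearby ones satisfy $|u-u'|\le2|\operatorname{Im}\langle u,u'\rangle|$. They all tend uniformly to $V$. Writing $\phi(u)=\arg\langle e,u\rangle$, we get for nearby $u,u'$
$$\phi(u')-\phi(u)=(1+o(1))\arg\langle u,u'\rangle.\tag{4.7}$$

Replacing each $x\neq p$ by $(e^{i\phi(v_x)}e)^\sharp$ therefore changes every phase $\omega$ by $o(1)$. For phases near $\pm\pi$, the sign is preserved by (4.7). So the type is unchanged. Since $S$ is reduced, the $v_x$ alternate with the $-v_x$ in the cyclic order, and $S$ has the type of $\Pi_M$ with $M=N-1$.

List half of these vectors in order as $u_0,\dots,u_M=-u_0$. Join consecutive ones by great-circle arcs. Let $\sigma_j$ be their lengths, which tend uniformly to $0$, and let $\theta_j=k_j\sigma_j$ be the integral of $\operatorname{Im}\langle u,du\rangle$ over the $j$-th arc. Then $\langle u_j,u_{j+1}\rangle=\cos\sigma_j+ik_j\sin\sigma_j$. By alternation, (4.6) applies to every step. It gives $\sigma_j\ge\eta$ and
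$$\sigma_j^2-\eta^2\ge2(\cos\eta-\cos\sigma_j)\ge(1+2\cos\eta)(1-k_j^2)\sin^2\sigma_j\ge\tfrac52(\sigma_j^2-\theta_j^2).$$
Put $\Theta=\sum\theta_j$ and $\Sigma=\sum\sigma_j\ge\Theta$. Minkowski's inequality yields
$$(M\eta)^2\le\tfrac52\Theta^2-\tfrac32\Sigma^2.$$

If $\Theta\le\pi$, then $M\eta\le\pi$. Otherwise we use $\Theta\to\pi$, which follows from (4.7). Formula (3.1) and $(l-1)(l-3)\ge0$ give $\Sigma^2\ge4\pi\Theta-3\pi^2$. So for large $N$,
$$(M\eta)^2\le\pi^2+\tfrac12(\Theta-\pi)(5\Theta-7\pi)\le\pi^2.$$
This proves Theorem B. ∎

## 5. The lower bound

For a type $\tau$, let $|\tau|$ be the full simplex on its labels. Let $O(\tau)\subset|\tau|$ consist of the faces on which $\chi$ vanishes.

We use the following known facts about closed connected combinatorial $d$-manifolds.

- Such a manifold is a PL sphere if it has fewer than $3\lceil d/2\rceil+3$ vertices [BK].
- The only non-sphere with $d=4$ and nine vertices is Kühnel's $\mathbb{CP}^2_9$ (see [BD]).

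The vertices of $\mathbb{CP}^2_9$ form the affine plane over $\mathbb F_3$, with one distinguished parallel class of lines. Its facets include the unions of two intersecting undistinguished lines. So the link of an undistinguished line is a hexagon.

**Lemma 6.** *If $Q$ is an essential quadruple of $\tau$, then $\partial|Q|\to O(\tau)$ is a homotopy equivalence.*

*Proof.* Let $\tau$ have $d+5$ labels, and let $O^*$ be the Alexander dual of $O(\tau)$. Its facets are the complements of the essential quadruples. The cocycle $\chi$ corresponds to a reduced $d$-cycle $c$ with coefficients $\pm1$ on these facets. We show by induction that $O^*$ is a PL $d$-sphere, the case $d=-1$ being trivial. Its links are the corresponding complexes for smaller nonzero types. So $O^*$ is an oriented closed combinatorial manifold.

Suppose three pairs of labels are the edges of a forest. By complementary minors, $\hat\chi$ of their three differences is, up to sign, the degree of the image of $c$ in the boundary of the simplex on the components of the forest. Lemma 2(c) therefore rules out:

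- four points when $d=0$, by merging the two positive points and merging the other three labels;
- a hexagon when $d=1$, by merging opposite vertices;
- two triangles when $d=1$, by merging them with matching orientations.

So $O^*$ is two points if $d=0$, and a cycle of length at most five if $d=1$. For $d\ge2$ it is connected, since $2(d+2)>d+5$. For $d=2$ all vertex degrees are at most five, so the Euler characteristic is positive and $O^*$ is a sphere. For $d\ge3$ the quoted facts leave only $\mathbb{CP}^2_9$, which is excluded by its hexagonal links.

By Alexander duality, $O(\tau)$ has the homology of $S^2$. It contains the full 2-skeleton, so it is simply connected. Finally, $\partial|Q|$ generates its second homology because $\chi(Q)=\pm1$. ∎

Let $K$ be a simplicial set whose $k$-simplices are types of $(k+1)$-tuples, closed under deleting, repeating and permuting labels. The zero types form its base point. Let $F(K)$ be the homotopy fibre of $\chi:K\to K(\mathbb Z,3)$. It fibres over $K$ with fibre $\mathbb{CP}^\infty$. Let $\beta_n\in H_{2n}(F(K))$ be the class of $\mathbb{CP}^n\subset\mathbb{CP}^\infty$.

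The next result is modelled on Serre's computation $H_{2n}(S^3\langle3\rangle)=\mathbb Z/n$.

**Proposition 7.** *Let $q>1$ be a power of a prime $\ell$, with $q\mid n$, and put $j=\lfloor(q-1)/2\rfloor$. Suppose $K$ has no reduced type with $4j+4$ labels. Then $m\beta_n=0$ implies $\ell\mid m$.*

*Proof.* On rational chains, antisymmetrization in the labels is chain homotopic to the identity, by acyclic models. It annihilates every type with twins. Hence $H^{4j+3}(K;\mathbb Q)=0$.

Let $\mathcal C$ be the category of simplices of $K$ and face inclusions, and let $\mathcal C_+$ be the full subcategory of nonzero types. Then $\operatorname{hocolim}_{\mathcal C}|\tau|\simeq K$. This space is the union of the contractible space $\operatorname{hocolim}_{\mathcal C}O(\tau)$ and of $\operatorname{hocolim}_{\mathcal C_+}|\tau|\simeq Z:=B\mathcal C_+$. Their intersection is $W=\operatorname{hocolim}_{\mathcal C_+}O(\tau)$.

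By Lemma 6, $W\to Z$ is, up to homotopy, an oriented $S^2$-fibration. So $K$ is its Thom space, with Thom class $\chi$. In particular $H^{4j}(Z;\mathbb Q)=0$.

Pull this decomposition back to $F(K)$. We get a homotopy pushout
$$F(K)=\mathbb{CP}^\infty\cup_{\tilde W}\tilde Z,$$
where $\pi:\tilde W\to\tilde Z$ is the pullback of $W\to Z$. The generator $x\in H^2(\mathbb{CP}^\infty)$ restricts to a generator on each fibre of $\pi$, since $\chi$ is the Thom class. By Leray–Hirsch, $x^2=c_1x-c_2$ on $\tilde W$, for some $c_i\in H^{2i}(\tilde Z;\mathbb Z)$.

The discriminant $\Delta=c_1^2-4c_2$ does not change when a class from the base is added to $x$. The Euler class of an $S^2$-fibration is torsion, so $W\to Z$ itself has a rational fibre generator. Hence $\Delta$ is rationally pulled back from $Z$, and $\Delta^j=0$ rationally.

Write formally $c_1=a+b$ and $c_2=ab$, and put $h_{n-1}=(a^n-b^n)/(a-b)$. Then $x^n-h_{n-1}x$ comes from $\tilde Z$. If $m\beta_n=0$, Mayer–Vietoris gives $z\in H_{2n}(\tilde W;\mathbb Z)$ with $\langle x^n,z\rangle=m$ and $\pi_*z=0$. Thus
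$$m=\langle h_{n-1},\pi_*(x\frown z)\rangle.$$
In $\mathbb Z[c_1,c_2]$, the polynomial $h_{q-1}$ divides $h_{n-1}$. Modulo $\ell$ we have $h_{q-1}\equiv(a-b)^{q-1}$, which is $\Delta^j$ for odd $q$ and $c_1\Delta^j$ for even $q$. So $h_{n-1}$ lies in the ideal $(\ell,\Delta^j)$. Multiples of $\Delta^j$ pair to zero with integral cycles, and therefore $\ell\mid m$. ∎

Now let $q=q(n)$ satisfy $2q\ge\max(N_0,8)$. This excludes only finitely many $n$. Put $r=D_{2q+1}$, and let $K$ consist of the types of tuples in $\mathbb{CP}^n$ of diameter less than $r$. By Theorem B,
$$\text{the only reduced type in $K$ with at least $2q$ labels is that of }\Pi_{2q-1}.\tag{5.1}$$

**Lemma 8.** *We have $\beta_n\ne0$ in $H_{2n}(F(K);\mathbb Z)$.*

*Proof.* If $q$ is odd, then $4j+4=2q+2$, and Proposition 7 applies.

Let $q$ be a power of $2$, and use $\mathbb Z_{(2)}$ coefficients. Let $K'\subset K$ consist of the types with fewer than $2q$ twin classes. Proposition 7 applies to $K'$.

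Let $P$ be the simplicial set consisting of a base point and the nonzero types pulled back from the pyramids $\Pi_M$, $M\le2q-1$, with the set of apex labels marked. Let $P'\subset P$ be the part with $M\le2q-3$. For $M\ge5$ the type determines the apex. So (5.1) gives $K=K'\cup_{P'}P$. Write $F(P)$ and $F(P')$ for the pullbacks of $F(K)$.

Filter $P$ by $M$. The simplicial set of maps $[k]\to\Pi_M$, modulo the non-surjective ones, is homotopy equivalent to $S^M$. The $M$-th filtration quotient is its quotient by the rotation group $\mathbb Z/M$, which has odd order. Hence $P$ and $P'$ have free reduced homology, concentrated in odd degrees at most $2q-1$. This has two consequences.

1. By the Serre spectral sequence, $\beta_n$ generates $H_{2n}(F(P'))$.
2. Modulo $2$, the class $x^q=Sq^q\cdots Sq^4Sq^2x$ transgresses into $H^{2q+1}(P;\mathbb F_2)=0$. So $x^q$, and hence $x^n$, extends over $F(P)$ modulo $2$.

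Suppose $\beta_n=0$ in $F(K)$. By Mayer–Vietoris and statement 1, there is $m\in\mathbb Z_{(2)}$ with $m\beta_n=0$ in $F(P)$ and $(m-1)\beta_n=0$ in $F(K')$. Then $m$ is even by statement 2, while $m-1$ is even by Proposition 7. This is a contradiction. ∎

It remains to compare $F(K)$ with $Y=Y_r(\mathbb{CP}^n)$. Types are locally constant, so they define a map $Y\to K$. Let $Y_0\subset Y$ be the realization of the tuples of zero type.

The tautological line bundle extends from $\mathbb{CP}^n$ to $Y_0$ as follows. At a point with labels $x_0,\dots,x_k$ and barycentric coordinates $t_l$, identify the line $x_i$ with the line $x_j$ by the unitary part of orthogonal projection, multiplied by
$$\exp\Big(\sqrt{-1}\,\sum_lt_l\,\omega(x_l,x_i,x_j)\Big).$$
These identifications are consistent because $\chi=0$, and they respect faces.

On the boundary of an essential 3-simplex, the Chern number of this bundle is $\pm\chi$ by (2.1), with a universal sign. Since $Y/Y_0$ has no simplices in degrees below three, these values determine $\delta c_1\in H^3(Y,Y_0;\mathbb Z)$. After dualizing the bundle if necessary, we have $\delta c_1=\chi$.

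Therefore $Y\to K$ lifts to a map $Y\to F(K)$ that restricts on $Y_0$ to the classifying map of the bundle. The lift sends $[\mathbb{CP}^n]$ to $\pm\beta_n\ne0$. So $[\mathbb{CP}^n]$ survives in $Y$, and
$$\operatorname{FillRad}\mathbb{CP}^n\ge\tfrac12D_{2q+1}.$$

## 6. The upper bound

Let $n\ge2$ be arbitrary, put $q=q(n)$, and take $r$ slightly larger than $D_{2q+1}$. In a projective line, let $C$ be the circle at distance $D_{2q+1}$ from a point $p$. Two points of $C$ whose longitudes differ by $2\pi q/(2q+1)$ are at distance $D_{2q+1}$.

Adamaszek and Adams [AA] proved that the Vietoris–Rips complex of the circle is homotopy equivalent to $S^{2q+1}$ for angular scales in $\big(\frac{2\pi q}{2q+1},\frac{2\pi(q+1)}{2q+3}\big]$. So $Y_r(C)$ is $2q$-connected. By obstruction theory for free actions, the inclusion $S^1=C\to Y_r(C)$ extends to an $S^1$-equivariant map $S(\mathbb C^{q+1})\to Y_r(C)$.

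The map $Y_r(C)\to Y_r(\mathbb{CP}^n)$ has two natural null-homotopies:

- Cone to $p$, by adding $p$ as a new label.
- Slide $C$ along meridians to the opposite pole, which decreases distances, and then cone to that pole.

Together they define a map on the suspension of $Y_r(C)$. On the suspension of $C$, this map is naturally homotopic to the inclusion of the line, by sliding each edge $(p,c)$ along its meridian.

Perform this construction over the manifold $\mathrm{Fl}$ of pairs of orthogonal lines $(L_0,L_1)$ in $\mathbb C^{n+1}$, with $p=L_0$. Put $\Lambda=\operatorname{Hom}(L_0,L_1)$. We find that the evaluation map
$$S(\mathbb R\oplus\Lambda)=\mathbb P(L_0\oplus L_1)\to\mathbb{CP}^n\to Y_r(\mathbb{CP}^n)$$
extends, up to homotopy, over the sphere bundle $S(\mathbb R\oplus\Lambda^{\oplus(q+1)})$.

Put $u=c_1(\Lambda)$ and $b=c_1(L_1^*)$. The monomials $b^{n-j}u^{j-1}$, $1\le j\le n$, form a basis of $H^{2n-2}(\mathrm{Fl};\mathbb Z)$. Let $A_j$ be the dual basis of homology, and let $\tilde A_j\in H_{2n}(S(\mathbb R\oplus\Lambda))$ be the transfer of $A_j$. The fibre integral of the $n$-th power of the hyperplane class is
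$$\frac{(b+u)^n-b^n}{u}=\sum_{j=1}^n\binom njb^{n-j}u^{j-1}.$$
So evaluation sends $\tilde A_j$ to $\pm\binom nj[\mathbb{CP}^n]$.

Inside the larger sphere bundle, $S(\mathbb R\oplus\Lambda)$ is the transverse zero set of a section of $\Lambda^{\oplus q}$. Hence $\tilde A_j$ maps to the transfer of $u^q\frown A_j$, which is zero for $j\le q$. Thus $\binom nj[\mathbb{CP}^n]=0$ in $Y_r(\mathbb{CP}^n)$ for $1\le j\le q$.

These binomial coefficients have greatest common divisor $1$. Indeed, a common prime divisor $\ell$ would divide $n$. If $\ell^k$ is the exact power of $\ell$ dividing $n$, then $\ell^k\le q$, and $\ell\nmid\binom n{\ell^k}$ by Lucas's theorem.

So $[\mathbb{CP}^n]$ vanishes in $Y_r(\mathbb{CP}^n)$, and $\operatorname{FillRad}\mathbb{CP}^n\le\frac12D_{2q+1}$. Together with Section 5, this proves Theorem A. ∎

## References

[AA] M. Adamaszek, H. Adams, *The Vietoris–Rips complexes of a circle*, Pacific J. Math. 290 (2017).

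[BD] B. Bagchi, B. Datta, *On Kühnel's 9-vertex complex projective plane*, Geom. Dedicata 50 (1994); *A short proof of the uniqueness of Kühnel's 9-vertex complex projective plane*, Adv. Geom. 1 (2001).

[BK] U. Brehm, W. Kühnel, *Combinatorial manifolds with few vertices*, Topology 26 (1987).

[CK] C. Croke, M. Katz, *Universal volume bounds in Riemannian manifolds*, arXiv:math/0302248.

[G] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983).

[K1] M. Katz, *The filling radius of two-point homogeneous spaces*, J. Differential Geom. 18 (1983).

[K2] M. Katz, *Diameter-extremal subsets of spheres*, Discrete Comput. Geom. 4 (1989).

[K3] M. Katz, *The rational filling radius of complex projective space*, Topology Appl. 42 (1991).

[KL] M. Katz, C. Lescop, *Filling area conjecture, optimal systolic inequalities, and the fiber class in abelian covers*, arXiv:math/0412011.

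[LMO] S. Lim, F. Mémoli, O. B. Okutan, *Vietoris–Rips persistent homology, injective metric spaces, and the filling radius*, Algebr. Geom. Topol. 24 (2024).

[MW] F. Mémoli, Q. Wang, *Critical diameters and Vietoris–Rips filtrations*, arXiv:2609.33009.
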